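# Reed–Muller Codes Attain the Dispersion of the Binary-Input Gaussian Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reed–Muller codes of constant rate are shown to attain the normal approximation on the binary-input Gaussian channel. Under maximum likelihood decoding, their block error probability is $\bar\Phi\big((C-R\ln2)\sqrt{N/V}\big)+o(1)$, where $N$ is the block length, $R$ the rate in bits, and $C$ and $V$ the capacity and dispersion in nats. No code of the same length and rate does asymptotically better. The proof shows that the output determines either almost all code bits or almost none. An intermediate state would make the code nearly a direct sum, and the weight hierarchy of Reed–Muller codes forbids this.

## 1. Introduction

Arıkan's polar codes [1] achieve capacity by keeping suitable rows of a Kronecker power of a $2\times2$ matrix. Nasser and Telatar [2] extended the method to arbitrary discrete channels and to the symmetric sum capacity of multiple access channels. These results settle the first-order term of the rate. The best codes also attain a second-order term, of size $N^{-1/2}$, whose constant is given by the channel dispersion [3], [4]. Arıkan's codes, decoded successively, are polynomially far from this benchmark [5]. Large kernels approach the right exponent, but do not give the constant [6].

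Reed–Muller codes keep the heaviest rows of the same matrix. They achieve capacity on erasure channels [7] and on all binary memoryless symmetric (BMS) channels [8]–[11]. On noisy channels, the gaps to capacity that we know of are only inverse polylogarithmic in $N$. Hassani et al. [12] showed that the block error transition is narrow on the erasure and binary symmetric channels, without locating it to that precision. A recent preprint [13] obtains optimal scaling on the erasure channel; we do not use it. In this paper we determine the second-order behavior on the Gaussian channel.

**Theorem 1.** *Fix $R_0\in(0,1/2)$. Let $\mathrm{RM}(r,m)$, of length $N=2^m$ and rate $R\in[R_0,1-R_0]$, be used on the channel $Y=\sqrt s\,X+\mathcal N(0,1)$, $X=\pm1$. Let $C$ and $V$ be the mean and variance of the information density for a uniform input. As $m\to\infty$, uniformly in $r$ and $s>0$, the block error probability of maximum likelihood decoding is*
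$$P_e=\bar\Phi\Big((C-R\ln 2)\sqrt{N/V}\Big)+o(1),$$
*where $\bar\Phi$ is the standard Gaussian tail function.*

The right-hand side is a lower bound for every code. So, at any fixed error probability in $(0,1)$, these codes need the same signal-to-noise ratio (SNR) as the best codes, up to $o(N^{-1/2})$. We make no claim about decoding complexity.

In [2], near equality in an entropy inequality forces the output to reveal a projection of the input. Our argument has a similar shape. Comparison with a slightly less capable channel forces almost every bit estimate to be nearly perfect or nearly useless. The perfectly estimated coordinates must then almost split the code.

We take the use of symmetry and nesting from [7]–[10], the comparison through Mrs. Gerber's lemma from [14], and Lemma 1 from [15]. Lemma 7 is in the spirit of Eldan's work on low-complexity gradients [16].

Section 2 contains the preliminaries, and section 3 introduces the transition curve. Section 4 gives two information inequalities. Sections 5, 6 and 7 treat short time scales, the tails of the curve, and long time scales. Theorem 1 is proved in section 8.

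## 2. Preliminaries

**Notation.** Logarithms are natural unless a base is shown. We put $\rho=R\ln2$ and $\lambda=m^{-1/2}$, and take $m$ large. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $R_0$. We write $\|\cdot\|$ for the Frobenius norm, $\|\cdot\|_*$ for the sum of the singular values, and $\oper{avg}$ for a time average.

### 2.1 Reed–Muller codes

For a binary linear code $D$ of rate $R_D$ and a set $S$ of coordinates, let $\operatorname{rk}_D(S)$ be the dimension of the projection on $S$. Let $D_S$ be the subcode supported in $S$. The *slack* of $S$ is $\operatorname{sl}_D(S)=\operatorname{rk}_D(S)-R_D|S|$. By duality,
$$\dim D_S=R_D|S|-\operatorname{sl}_{D^\perp}(S),\qquad \operatorname{sl}_D(S)=\operatorname{sl}_{D^\perp}(S^c).$$

Our code $\mathcal C=\mathrm{RM}(r,m)$ is invariant under the affine group, and its dual is a Reed–Muller code. On a flat of codimension $j$, its projection is $\mathrm{RM}(r,m-j)$ and its supported subcode is $\mathrm{RM}(r-j,m-j)$. Both have rate $R+O(j\lambda)$.

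We use three known facts about a Reed–Muller code $D$ whose rate is bounded away from 0 and 1.

**Fact 1.** *If $|S|\le2^{-i}N$ with $i\ge1$, then $\operatorname{sl}_D(S)\gtrsim\min(1,i\lambda)|S|$. Hence $\operatorname{sl}_D(S)\gtrsim\lambda\min(|S|,N-|S|)$ for all $S$.*

Indeed, by Wei's theorem [17], lexicographic initial segments minimize the rank among sets of a given size. Such a segment lies in a flat of codimension $i$. There the projected code is transitive, and its rate exceeds $R_D$ by $\gtrsim\min(1,i\lambda)$.

**Fact 2** ([7], by the Bourgain–Kalai theorem). *Let $U_p$ contain each coordinate independently with probability $p=1-R_D-\gamma$, where $\gamma>0$ is small. Then $\mathbb E\dim D_{U_p}\lesssim Ne^{-c\gamma m\log m}$ for a constant $c>0$.*

**Fact 3** ([18]). *For fixed $z\in(0,1)$ and $a>0$, the sum of $z^{|f|}$ over $f\in D$ with $0<|f|\le N^{1-a}$ tends to 0.*

**Lemma 1.** *For a linear code $D$ and weights $z_x\in[0,1]$, let $K_D=\log\sum_{f\in D}\prod_xz_x^{f_x}$. The same sum over a coset is at most $e^{K_D}$. Let $p=1-R_D-\gamma$ and $\Gamma=\mathbb E\dim D_{U_p}$.*

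*(a) If $1\le1+z\le2^p$, then $K_D\le\Gamma+\sum_x\big(\log\frac{1+z_x}{1+z}\big)^+$.*

*(b) If $z_x=1$ on $S$ and $z_x=2^{p/2}-1$ elsewhere, then $K_D\le\Gamma+\ln2\,\big((R_D+\gamma)|S|-\tfrac12\operatorname{sl}_{D^\perp}(S)\big)$.*

*Proof.* The summand has a nonnegative Fourier transform, which gives the claim about cosets. As a function of one weight, the sum is therefore $Z_0(1+z_xy)$ with $y\in[0,1]$. We have $\log(1+z_xy)\le\log_2(1+z_x)\log(1+y)$. Applying this to each coordinate gives $K_D\le\ln2\;\mathbb E\dim D_U$, where $U$ contains each $x$ independently with probability $\log_2(1+z_x)$.

Adding a point to $U$ raises $\dim D_U$ by at most 1, which proves (a). For (b), supermodularity makes $p'\mapsto\mathbb E\dim D_{S\cup U_{p'}}$ convex. Its value is $\dim D_S$ at $0$, and at most $\Gamma+(1-p)|S|$ at $p$. ∎

### 2.2 A family of channels

We identify the output of a BMS channel with half its log-likelihood ratio, $h$. The Gaussian channel $G(t)$ has $h=tX+\sqrt t\,\zeta$ with $\zeta$ standard Gaussian. Independent outputs are combined by adding them. Put
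$$\psi(u)=\sum_{k\ge1}\frac{u^k}{2k(2k-1)},\qquad J(b)=\mathbb E\,\psi(b^2\tanh^2h),\qquad w(b)=b^2(1-b^2).$$
The capacity is $C=J(1)$, and an input of mean $b$ has mutual information $C-J(b)$.

Let $G(s_R)$ have capacity $\rho$. Fix a small constant $s_0>0$ and choose a binary symmetric channel (BSC) which, combined with $G(2s_0)$, has capacity $\rho$. For $\theta\in[0,1/2]$, define a *base channel* with output $d$:

- with probability $1-\theta$, it is $G(s_R-s_0)$;
- with probability $\theta$, it is this BSC combined with $G(s_0)$.

Let $W_{\theta,t}$ be the base channel combined with $G(t)$. Thus $W_{0,t}$ is Gaussian, and $W_{\theta,s_0}$ has capacity $\rho$ for every $\theta$.

**Lemma 2.** *For small constants $s_0,c_0$, if $\theta$ varies with the capacity held at a value within $c_0$ of $\rho$, then $\partial_\theta J(b)\gtrsim w(b)$.*

*Proof.* The derivative of $y\mapsto\psi(b^2\psi^{-1}(y))$ is $b^2\psi'(b^2u)/\psi'(u)$, where $u=\psi^{-1}(y)$. Since $\psi'$ has positive coefficients, $u\psi''(u)/\psi'(u)$ has a positive derivative. So the map is concave, with second derivative $\lesssim-w(b)$ for $u$ in compact subsets of $(0,1)$. Jensen's inequality gives $J_{\rm BSC}-J_G\gtrsim w$ for the BSC and the Gaussian channel of capacity $\rho$.

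As $s_0\to0$ and then $c_0\to0$, $\partial_\theta J$ tends to this difference in $C^3[-1,1]$. The error is even and vanishes at $0$ and $\pm1$, so it is a small multiple of $w$. ∎

From now on, $t$ is restricted to the range $|C(t)-\rho|\le c_0$, and we call it *time*.

**Remark 1.** Given the input, the density of $d$ is within constant factors of a Gaussian density. So $d$ is a Lipschitz function of a standard Gaussian variable. Moreover, for any input distribution, the pair of outputs satisfies a logarithmic Sobolev inequality with a bounded constant. This follows from the corresponding inequality for Gaussian mixtures [19] and the Holley–Stroock perturbation lemma.

### 2.3 Posterior quantities

Let $X\in\{\pm1\}^N$ be a uniform codeword. Coordinate $x$ has output $Y_x=(d_x,y_x)$, where $y_x=tX_x+B_x(t)$ and the $B_x$ are Brownian motions. Put
$$h_x=d_x+y_x,\quad\tau_x=\tanh h_x,\quad\mu_x=\mathbb E[X_x|Y],\quad b_x=\mathbb E[X_x|Y_{-x}],\quad A=\operatorname{Cov}(X|Y).$$
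Given $X_x$, the output $Y_x$ is independent of $Y_{-x}$. Write $\partial_y=\partial/\partial h_y$. From $\mu_x=(b_x+\tau_x)/(1+b_x\tau_x)$ we get, for $y\ne x$ and a factor $\omega_x\in[e^{-2|h_x|},e^{2|h_x|}]$,
$$e^{-2|h_x|}|b_x|\lesssim|\mu_x-\tau_x|\le2|b_x|,\qquad 1-b_x^2=\omega_x(1-\mu_x^2),\qquad\partial_yb_x=\omega_xA_{xy}.\tag1$$

The process $b_x(t)$ is a martingale with quadratic variation rate $D_x=\sum_{y\ne x}(\partial_yb_x)^2$. Define
$$q(t)=\mathbb Eb_x^2,\qquad\bar q=\min(q,1-q),\qquad\sigma(t)=\mathbb Ew(b_x).$$
These do not depend on $x$, and $q'=\mathbb ED_x$.

Let $\pi$ be the output distribution of one channel use with a uniform input. Put
$$\alpha=-\log\Pr(X|Y),\qquad\beta=\log\frac{dP_Y}{d\pi^N}(Y),\qquad\iota=\sum_x(X_xh_x-\log\cosh h_x).$$
Then $\alpha-\beta=\rho N-\iota$ and $\mathbb Ee^{-\beta}\le1$. Also $\mathbb E\alpha=H(X|Y)$ and $\mathbb E\beta=NC-I(X;Y)$.

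Let $u^0=|\mu-\tau|^2/N$ and $u^1=|X-\mu|^2/N$, so that $\mathbb Eu^0\asymp q$ and $\mathbb Eu^1\asymp1-q$. With $\tilde B$ the innovation Brownian motion, Itô's formula gives
$$d\alpha=-\tfrac N2u^1dt-(X-\mu)\cdot dB,\qquad d\beta=\tfrac N2u^0dt+(\mu-\tau)\cdot d\tilde B.\tag2$$
Finally, Han's inequality (see Lemma 6) and subadditivity of entropy give
$$\mathbb E\beta\lesssim Nq,\qquad\mathbb E\alpha\lesssim N\sqrt{1-q}.\tag3$$

## 3. The transition curve

**Definition 1.** The *integrated loss* is
$$\mathcal V(\theta)=\frac1N\int_{|C-\rho|\le c_0}\min(\mathbb E\alpha,\mathbb E\beta)\,dC.$$

At fixed capacity, the chain rule gives $\partial_\theta I(X;Y)=-N\,\mathbb E\,\partial_\theta J(b_x)$. By Lemma 2, $I(X;Y)$ decreases with $\theta$, and
$$\mathcal V'(\theta)\gtrsim\int\sigma(t)\,dt.\tag4$$
Fix $\nu=10^{-5}$. Sections 3 to 7 prove the following.

**Theorem 2.** *$\mathcal V(\theta)\le N^{-1+\nu}$ for $\theta\le1/8$.*

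We begin with a coarse estimate, obtained by the nesting argument of [10].

**Lemma 3.** *There is a time $t^*$ with $q(t^*)=1/2$. It satisfies $|C(t^*)-\rho|\lesssim\lambda\log m$, and $|t-t^*|\lesssim\lambda\log(m/\bar q(t))$ for all $t$.*

*Proof.* We claim that the odds $q/(1-q)$ at least double when $m$ increases by 1. Condition on the all-ones codeword. The estimate of $X_x$ from a hyperplane through $x$ has mean $q$ and variance $q(1-q)$. Average it over these hyperplanes. A nonempty set avoiding $x$ lies in at most half of them, so the Hoeffding decomposition bounds the variance of the average by $q(1-q)/2$. The optimal estimate therefore has second moment at least $q^2/(q^2+q(1-q)/2)$, proving the claim.

Let $\Delta=|C-\rho|\ge\lambda$, and let $i$ be a small multiple of $\Delta\sqrt m$. If $C>\rho$, apply (3) to $\mathrm{RM}(r,m-i)$ and then the claim; the odds are $\gtrsim2^i\Delta$. If $C<\rho$, apply (3) to $\mathrm{RM}(r,m+i)$; the odds are $\lesssim2^{-i}\Delta^{-2}$. ∎

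**Definition 2.** The *decoded set* is $P(t)=\{x:|b_x|\ge1/2\}$. The *minority set* $S(t)$ is $P(t)$ for $t<t^*$, and its complement for $t>t^*$.

We have $\Pr(x\in S)=\bar q+O(\sigma)$. For $s,s'$ on the same side of $t^*$, the martingale property gives
$$\mathbb E|S(s)\triangle S(s')|\lesssim\big(|q(s)-q(s')|+\sigma(s)+\sigma(s')\big)N.\tag5$$

**Definition 3.** Let $\delta,\Delta\ge N^{-2}$ and $k\ge1$. The interval $I=[t-\Delta,t+\Delta]$ is *$(\delta,k,\eta)$-calm* if:

- $\bar q\le\delta$ on $I$;
- $q(t+\Delta)-q(t-\Delta)\le\eta\delta$;
- both $\sigma(t)$ and $\operatorname{avg}_I\sigma$ are at most $k\Delta\delta$.

It is *occupied* if also $t^*\notin I$ and $\bar q\ge\delta/4$ on $I$. We put $\ell=\log(1/(\delta\Delta))$.

**Lemma 4.** *Let $I$ be calm, and let $g$ be a fixed smooth function with $g'$ supported in $1/3\le|b|\le2/3$. Let $M(s)$ be the Jacobian of $(g(b_x(s)))_x$ with respect to $h$. For an average over a subinterval of length at least $\Delta/2$, with deterministic weights $|a(s)|\le1$,*
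$$\mathbb E\|\operatorname{avg}a(s)M(s)\|^2\lesssim\ell k\delta N.$$

*Proof.* By Cauchy–Schwarz, row $x$ has squared norm $\lesssim\operatorname{avg}g'(b_x)^2\cdot\Delta^{-1}\int_ID_x$. The first factor is bounded and has mean $\lesssim k\Delta\delta$. The quadratic variation $\int_ID_x$ of a bounded martingale has an exponential tail. Truncate it at a large multiple of $\ell$. ∎

**Lemma 5.** *Let $I$ have length $2\Delta$, with $t^*\notin I$ and $\bar q\le\delta$ on $I$. With probability $1-O(N^{-9})$, for $i=0,1$,*
$$|\operatorname{avg}u^i-\mathbb E\operatorname{avg}u^i|\lesssim\frac m{\Delta\sqrt N},\qquad\Big(\frac{\operatorname{avg}|S|}N\Big)^2\lesssim\delta+\frac m{\Delta\sqrt N}.$$

*Proof.* Given $X$, the variables $\alpha$ and $\beta$ are $O(\sqrt N)$-Lipschitz functions of standard Gaussians. The martingales in (2) have quadratic variation $O(N\Delta)$. This proves the first bound.

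Take $i=0$ before $t^*$ and $i=1$ after it, so that $\mathbb Eu^i\lesssim\delta$. By (1), each $x\in S$ contributes $\gtrsim e^{-4|h_x|}$ to $Nu^i$. Cauchy–Schwarz gives
$$(\operatorname{avg}|S|)^2\lesssim N\operatorname{avg}u^i\cdot\operatorname{avg}\sum_xe^{4|h_x|}.$$
The last factor is a sum of independent terms with all moments bounded, so it is $O(N)$ with the required probability. ∎

## 4. Two information inequalities

We will disclose a randomized function $Z$ of $Y$ that describes the decoded bits but depends little on any single output.

**Lemma 6.** *For a set $F$ of coordinates, let $\mathcal I=\sum_{x\in F}I(Y_x;Z|Y_{-x})$. Then*
$$I(X_F;Z|Y_{F^c})\le I(Y_F;Z|Y_{F^c})\le|F|\,\mathbb EJ(b_x)+\mathcal I,\tag6$$
$$H(X_F|Z,Y_{F^c})\ge|F|\big(C-\mathbb EJ(b_x)\big)-\mathcal I.\tag7$$
*Moreover, $\mathcal I$ is at most a constant times the expected trace of the Fisher information of $Z$ with respect to $Y_F$.*

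*Proof.* Han's inequality for relative entropy bounds the expected divergence of the law of $Y_F$ given $(Y_{F^c},Z)$ from $\pi^F$ by
$$\sum_{x\in F}\big[I(Y_x;Y_{-x})+I(Y_x;Z|Y_{-x})\big]=|F|\,\mathbb EJ(b_x)+\mathcal I.$$
This divergence equals $I(Y_F;Z|Y_{F^c})+C|F|-I(X_F;Y_F|Y_{F^c})$. The last mutual information is at most both $C|F|$ and $H(X_F|Y_{F^c})$, which gives (6) and (7). For the final claim, apply the logarithmic Sobolev inequality of Remark 1 to the density of $Z$ as a function of $Y_x$, and integrate. ∎

The next lemma shows how to hide a Jacobian that is approximately of low rank.

**Lemma 7.** *Let $f(v)$ be a smooth vector function and $M(v)$ a smooth matrix function. Put*
$$Z=f+\varepsilon M\xi'+\kappa^{-1/2}\xi,\qquad\Sigma=\varepsilon^2MM^T+\kappa^{-1}\mathrm{Id},$$
*where $\xi,\xi'$ are independent standard Gaussian vectors. The trace of the Fisher information of $Z$ with respect to $v$ is at most*
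$$\operatorname{tr}(\nabla f^T\Sigma^{-1}\nabla f)+2\kappa\varepsilon^2\|\nabla M\|^2.$$
*If $M=M'+M''$ has singular values $s_i$, then*
$$\Psi(M):=\operatorname{tr}(M^T\Sigma^{-1}M)=\sum_i\frac{\kappa s_i^2}{1+\kappa\varepsilon^2s_i^2}\le\kappa\|M'\|^2+\frac{\sqrt\kappa}{\varepsilon}\|M''\|_*.$$

*Proof.* The covariance contributes $\frac12\|\Sigma^{-1/2}(\partial\Sigma)\Sigma^{-1/2}\|^2$ for each partial derivative $\partial$. The matrices $\varepsilon\Sigma^{-1/2}M$ and $\kappa^{-1/2}\Sigma^{-1/2}$ have operator norm at most 1, which gives the first claim.

The matrix $\Sigma^{-1}M$ has squared Frobenius norm at most $\kappa\Psi$ and operator norm at most $\sqrt\kappa/(2\varepsilon)$. Pairing it with $M'+M''$ gives $\Psi\le\sqrt{\kappa\Psi}\,\|M'\|+\sqrt\kappa\|M''\|_*/(2\varepsilon)$, and the second claim follows. ∎

## 5. Short time scales

The main result of this section says that, in a short calm interval, almost all bits are decoded or almost none are.

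**Proposition 1.** *If $[t-\Delta,t+\Delta]$ is $(\delta,k,\eta)$-calm and $\Delta\le1/m$, then*
$$\mathbb E\min(|P(t)|,N-|P(t)|)\lesssim m^4(\eta+k\Delta^{0.04})\,\delta N.$$

*Proof.* **Step 1: a smooth description of the decoded bits.** Fix a smooth odd $g:[-1,1]\to[-1,1]$, equal to 0 on $[0,1/3]$ and to 1 on $[2/3,1]$. Averaging over $s\in[t-\Delta,t-\Delta/2]$, put
$$f(Y)=\mathbb E[\operatorname{avg}g(b(s))\mid Y(t)].$$
Given $Y(t)$, the vector $h(s)$ is $d+(s/t)y$ plus a Brownian bridge. So
$$M:=\partial f/\partial y=\mathbb E[\operatorname{avg}(s/t)M(s)\mid Y(t)],$$
and $\partial f/\partial d$ is the same expression without the weight $s/t$.

Condition first on the output at time $t-\Delta/2$. This writes both Jacobians as Gaussian convolutions in $y$, of variance $\asymp\Delta$, of functions to which Lemma 4 applies. By Bessel's inequality, one further derivative in $y$ costs a factor $O(1/\Delta)$ in squared norm. Mixed derivatives commute, so
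$$\mathbb E\|M\|^2+\Delta^{-2}\,\mathbb E\|\partial f/\partial d-M\|^2+\Delta\,\mathbb E\|\nabla M\|^2\lesssim mk\delta N.\tag8$$

**Step 2: $M$ is approximately of low rank.** By (1), $M(s)=GO$. Here $O$ is the off-diagonal part of $A$, and $G$ is diagonal with entries $g'(b_x)\omega_x$. Note that $\operatorname{avg}\mathbb E\|G\|^2\lesssim k\Delta\delta N$.

Let $\Lambda=\Delta^{-0.96}$, and let $\Pi$ be the spectral projection of $A$ on the eigenvalues above $\Lambda$. Since $A\succeq0$ and $A_{xx}\le1$,
$$\|GO(\mathrm{Id}-\Pi)\|^2\lesssim\Lambda\|G\|^2,\qquad\|GO\Pi\|_*\le2\|G\|\sqrt{\operatorname{tr}A\Pi}.$$

For the projection $\Pi'$ on the eigenvalues in $(L,2L]$, $L\ge\Lambda$, we have $L\operatorname{tr}A\Pi'\lesssim\|O\Pi'\|^2$. Row $x$ of $O\Pi'$ has squared norm $\lesssim\min(e^{4|h_x|}D_x,L)$. There are at most $m$ dyadic ranges, so
$$\mathbb E\operatorname{tr}A\Pi\lesssim mN\,\mathbb E\min(D_x,\Lambda)/\Lambda.$$

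Put $a=\Delta^{0.4}$. The probability that $a<|b_x|<1-a$ has time average $\lesssim k\Delta\delta/a^2$. For the other values of $b_x$, take the even convex $\phi$ with $\phi(0)=0$ whose second derivative is the indicator of those values. It is $2a$-Lipschitz and at most $b^2$. The expected quadratic variation accumulated there during $[t-\Delta,t]$ is
$$2\,\mathbb E[\phi(b_x(t))-\phi(b_x(t-\Delta))].$$
If $q(t)\le\delta$, this is at most $2\mathbb E\phi(b_x(t))\lesssim\sqrt a\,\delta+\sigma(t)$. Otherwise $1-q(t-\Delta)\lesssim\delta$, and it is at most $4a\,\mathbb E(1-|b_x(t-\Delta)|)\lesssim a\delta$. Therefore
$$\operatorname{avg}\mathbb E\min(D_x,\Lambda)/\Lambda\lesssim k\Delta^{0.16}\delta.$$

Norms are convex, so we may average the decomposition of $M(s)$. We obtain $M=M'+M''$ with
$$\mathbb E\|M'\|^2\lesssim k\Delta^{0.04}\delta N,\qquad\mathbb E\|M''\|_*\lesssim\sqrt m\,k\Delta^{0.58}\delta N.$$

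**Step 3: the decoded set has small slack.** Define $Z$ as in Lemma 7, with $\kappa=m^2$ and $\varepsilon=\Delta^{0.52}$. Take $F$ to be all coordinates. By (8) and Step 2,
$$\mathcal I\lesssim m^3k\Delta^{0.04}\delta N.$$

Round each $Z_x$ to the nearest element of $\{-1,0,1\}$. We claim that the result equals $X_x\mathbf 1_{x\in P}$ except at $O((\eta+mk\Delta)\delta N)$ coordinates in expectation. Indeed:

- $\mathbb E|f-g(b(t))|^2\lesssim\eta\delta N$;
- $\Pr(g(b_x(t))\ne X_x\mathbf1_{x\in P})\lesssim\sigma(t)$;
- $\mathbb E|\varepsilon M\xi'|^2\lesssim\varepsilon^2mk\delta N$;
- all coordinates of $\xi/m$ are below $1/10$, except with probability $N^{-\omega(1)}$.

Describing an exceptional coordinate costs $O(m)$ nats on average. Once they are described, $P$ and $X_P$ are known. Write $E=m^3(\eta+k\Delta^{0.04})\delta N$. Then
$$H(X|Z)\le\rho N-\ln2\;\mathbb E\operatorname{rk}_{\mathcal C}(P)+O(E).$$
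Also $N\,\mathbb EJ(b_x)=C\,\mathbb E|P|+O(\sigma(t)N)$. Use (6) if $C\le\rho$, and (7) otherwise. In both cases $\mathbb E\operatorname{sl}_{\mathcal C}(P)\lesssim E$. Fact 1 completes the proof. ∎

**Corollary 1.** *There is no occupied $(\delta,k,m^{-5})$-calm interval with $k\lesssim m^7$ and $m^2N^{-1/2}\le\Delta\le m^{-300}$.*

*Proof.* Proposition 1 would give $\mathbb E\min(|P|,N-|P|)=o(\delta N)$. Since $\mathbb E|S(t)|\gtrsim\delta N$, we have $|S(t)|\ge N/2$ with probability $\gtrsim\delta$. By (5), $\operatorname{avg}|S|\ge N/4$ with probability $\gtrsim\delta$. Lemma 5 then forces $\delta\gtrsim1$.

So $q(t)$ is bounded away from 0 and 1, and $|P(t)|=o(N)$ with probability $\gtrsim1$. By (1) and calmness, $\operatorname{avg}u^0=o(1)$ with probability $\gtrsim1$. But its mean is $\gtrsim1$, contradicting Lemma 5. ∎

## 6. Restriction to a flat

On longer time scales, the error in Proposition 1 is too large. We use instead that the outputs on a small flat have little influence on the estimates inside it.

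**Proposition 2.** *Let $t\ne t^*$ and $\delta=\bar q(t)\ge N^{-4}$. Let $F$ be a flat of codimension $j\le2\log^4m$. Let $D$ be $\mathrm{RM}(r-j,m-j)$ if $t<t^*$, and the dual of $\mathrm{RM}(r,m-j)$ if $t>t^*$. For a large constant $K_0$, put*
$$\gamma=(j+\log m)\lambda+K_0\frac{\log(m/\delta)}{m\log m}.$$
*Then*
$$\sigma(t)+\frac{\mathbb E\operatorname{sl}_D(S(t)\cap F)}{|F|}\lesssim\gamma\log(1/\gamma)\,\delta+m^52^{-j}q'(t).$$

*Proof.* Let $Z=b_F+m^{-2}\xi$ and $E=\delta/m+m^42^{-j}q'(t)$. By double transitivity and Lemma 6, $\mathcal I\lesssim E|F|$.

We can estimate $b_F$ from $(Z,Y_{F^c})$ with mean square error $O(E|F|)$. For $t<t^*$, combine (6) with the I-MMSE relation [20], which bounds that error by $2m^{-4}I(Y_F;Z|Y_{F^c})$. For $t>t^*$, round $Z_x$ to its sign when $|Z_x|\ge1-2/m$, and leave it unchanged otherwise.

Put $a_x=\mathbb E[X_x|Z,Y_{F^c}]$ and $\hat a_x=\mathbb E[X_x|Z,Y_{-x}]$. Both $a_x$ and $b_x$ are conditional expectations of $\hat a_x$. By Pinsker's inequality and the preceding estimate, both are within $O(E)$ of it in mean square, on average over $F$. Taylor's formula therefore lets us replace $b_x$ by $a_x$ in the expectation of any function with bounded second derivative, at cost $O(E)$.

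Let $\tilde S\subset F$ be the minority set defined from $a$. Then $\mathbb E|\tilde S\triangle(S\cap F)|\lesssim(\sigma+E)|F|$, so it suffices to treat $\tilde S$. By Fact 2, every $\Gamma$ arising below from Lemma 1 is $O(E|F|)$. We will also use
$$\psi(a^2)-J(a)\ge(1-\mathbb E\tanh^2h)\,\psi(a^2)\gtrsim a^2.\tag9$$

**Case $t<t^*$.** By Lemma 3, $C\le R_D\ln2+O(\gamma)$. The law of $X_F$ given $Y_{F^c}$ is invariant under $D$. Let $z_x\in(-1,1)$ be functions of $(Z,Y_{F^c})$. The variational formula for relative entropy gives
$$I(X_F;Z|Y_{F^c})\ge\mathbb E\Big[\sum_{x\in F}\log(1+z_xX_x)-K_{D^\perp}\Big],\tag{10}$$
where $K_{D^\perp}$ has weights $|z_x|$.

First let $z_x$ be $a_x$ clipped to $[-z,z]$. Choose $\log(1+z)=C-O(\gamma)$ so that Lemma 1(a) gives $K_{D^\perp}\le\Gamma$. The conditional mean $\varphi(a_x)$ of $\log(1+z_xX_x)$ equals $\psi(a_x^2)$ on $[-z,z]$, and is affine in $|a_x|$ beyond.

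If $\log(1+z)$ were exactly $C$, we would have $\varphi-J\gtrsim w$. On $[0,z]$ this is (9), and on $[z,1]$ the difference is concave and vanishes at 1. The actual $z$ changes $\varphi(a)$ by $O(\gamma a^2)$. Comparing (10) with (6) gives $\sigma\lesssim\gamma\delta+E$.

Next take $z_x=(1-\gamma)\operatorname{sign}a_x$ on $\tilde S$, and $z_x=0$ elsewhere. Now $K_{D^\perp}\le\ln2\,(|\tilde S|-\operatorname{rk}_D\tilde S)$. Since $J(a)=C\mathbf1_{|a|\ge1/2}+O(w(a))$, (6) and (10) give
$$\mathbb E\operatorname{sl}_D(\tilde S)\lesssim\log(1/\gamma)(\gamma\delta+E)|F|.$$

**Case $t>t^*$.** Now $X_F\in D^\perp$ and $C\ge R_{D^\perp}\ln2-O(\gamma)$. Put $e_x=(1-|a_x|)/2$. The errors of the signs of $a$ lie in a known coset of $D^\perp$. Gibbs' inequality gives, for weights $z_x\in(0,1]$,
$$H(X_F|Z,Y_{F^c})\le\mathbb E\Big[\sum_{x\in F}e_x\log(1/z_x)+K_{D^\perp}\Big].\tag{11}$$

Take $z_x=\max(z,e_x/(1-e_x))$, with $\log(1+z)=\ln2-C-O(\gamma)$ chosen so that Lemma 1(a) applies. Apart from $\Gamma$, coordinate $x$ contributes
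$$\varphi(a_x)=\begin{cases}e_x\log(1/z)&\text{if }z_x=z,\\ \ln2-\psi(a_x^2)-\log(1+z)&\text{otherwise.}\end{cases}$$
If $\log(1+z)$ were exactly $\ln2-C$, then (9) and concavity would again give $C-J-\varphi\gtrsim w$. The actual $z$ changes $\varphi(a)$ by $O(\gamma(1-a^2))$. So (7) gives $\sigma\lesssim\gamma\delta+E$.

Finally, use in (11) the weights of Lemma 1(b) for the set $\tilde S$. Outside $\tilde S$ we have $e_x\lesssim w(a_x)$. Comparing with (7) gives $\mathbb E\operatorname{sl}_D(\tilde S)\lesssim(\gamma\delta+E)|F|$. ∎

Fix a constant $t_0>0$ such that $[t^*-t_0,t^*+t_0]$ lies inside our time range.

**Corollary 2.** *If $m^{-300}\le|u|\le t_0$ and $\bar q(t^*+u)\ge N^{-3}$, then $\bar q(t^*+u/2)\ge e^{-\log^3m}$. In particular, $\bar q(t^*\pm t_0)<N^{-3}$.*

*Proof.* Otherwise $\bar q$ is monotone and stays in $[N^{-3},e^{-\log^3m}]$ on an interval of length $m^{-300}/2$. On some subinterval $I$ of length $m^{-302}$, it equals $(1+O(1/m))\delta$ for a fixed $\delta$.

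Apply Proposition 2 with $j=\lceil400\log_2m\rceil$, and average over $I$. Put $\delta_1=\max(\delta^{1/4},2^{-\sqrt m})$. Then $\operatorname{avg}\sigma=o(\delta)$, and $\gamma\log(1/\gamma)=o(\lambda\log(1/\delta_1))$. By Fact 1, the events $|S\cap F|\le\delta_1|F|$ contribute only $o(\delta|F|)$ to $\operatorname{avg}\mathbb E|S\cap F|$.

Sum over the translates of $F$. For some $s\in I$ with $\sigma(s)=o(\delta)$, we get
$$\mathbb E\big[|S(s)|;\ |S(s)|\ge\delta_12^{-j}N\big]\gtrsim\delta N.$$
By (5), $\operatorname{avg}|S|\ge\delta_12^{-j-1}N$ with probability $\gtrsim\delta$. This contradicts Lemma 5, because $\delta_1^24^{-j}$ is much larger than $\delta+N^{-0.4}$.

The last assertion follows from Lemma 3. ∎

## 7. Long time scales

**Proposition 3.** *For a sufficiently small constant $\eta$, there is no occupied $(\delta,k,\eta)$-calm interval with*
$$\delta\ge e^{-\log^3m},\qquad k\le\log^7m,\qquad m^{-301}\le\Delta\le m^{-0.4}.$$

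*Proof.* Suppose there is one. We will show that the minority set responds to the noise in many independent directions, which is incompatible with small slack on a flat.

Condition on the all-ones codeword. By Remark 1, the outputs at time $t$ are Lipschitz functions of a standard Gaussian vector $z\in\mathbb R^{2N}$, with two entries $z_x$ per coordinate. One of them, $\zeta_x$, gives $y_x=t+\sqrt t\,\zeta_x$.

Take $g$ from Proposition 1. Let $\chi=g^2$ before $t^*$, and $\chi=1-g^2$ after it. Put
$$f(z)=\mathbb E[\operatorname{avg}_{[t-\Delta,t]}\chi(b(s))\mid z],\qquad L=\log^{10}m,\qquad\varepsilon=\eta/L.$$
By Lemma 4, $\mathbb E\|\nabla f\|^2\lesssim L\delta N$. Define
$$\bar f(z)=\mathbb E_{z''}f(\sqrt{1-\varepsilon}\,z+\sqrt\varepsilon\,z''),\qquad M=\nabla\bar f,$$
where $z''$ is standard Gaussian. The usual Ornstein–Uhlenbeck estimates and calmness give
$$\mathbb E|\bar f-\mathbf1_{S(t)}|^2\lesssim\eta\delta N,\qquad\mathbb E\|M\|^2\lesssim L\delta N,\qquad\varepsilon^2\,\mathbb E\|\nabla M\|^2\lesssim\eta\delta N.$$
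Each row of $M$ has squared norm at most $1/\varepsilon$.

Let $Z=\bar f+\varepsilon M\xi'+\kappa^{-1/2}\xi$, with $\kappa=\Delta^3\delta^2$. By Lemma 7 and the Gaussian logarithmic Sobolev inequality,
$$I(z;Z)\le\mathcal I:=\sum_xI(z_x;Z|z_{-x})\lesssim\mathbb E\Psi(M)+\kappa\eta\delta N\lesssim\kappa L\delta N.\tag{12}$$
In particular, $\sqrt{N\mathcal I}=o(\Delta\delta N)$.

**Step 1: $Z$ does not predict the minority set.** Let $v=\mathbb E[\bar f|Z]\in[0,1]^N$, so $\mathbb E\sum v_x=\mathbb E|S|+O(\eta\delta N)$. Let $h^\pm$ be obtained from the same $z$ by using time $t\pm\Delta v_x$ at coordinate $x$. The function $\alpha$ is convex in $h$, with gradient $\mu-1$. Therefore
$$\alpha(h^\pm)-\alpha(h)\ge\mp\Delta\sum_xv_x\Theta_x-O\Big(\Delta^2\sum_xv_x|\zeta_x|\Big),\qquad\Theta_x=(1-\mu_x)\Big(1+\frac{\zeta_x}{2\sqrt t}\Big).$$
Truncating $\zeta_x$ shows that the last term has mean $o(\Delta\delta N)$.

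For a deterministic $v$, the derivative of $\mathbb E\alpha$ in the time of coordinate $x$ is minus half the minimum mean square error of $X_x$. By monotonicity, that error lies between its values at the uniform times $t\pm\Delta$. Calmness then shows that the left side has mean
$$\mp\Delta\sum_xv_x(\mathbb E\Theta_x+O(\eta)).$$
The left side is $O(\sqrt N)$-Lipschitz in $z$. By Gaussian concentration and the variational formula for relative entropy, letting $v$ depend on $Z$ changes this mean by $O(\sqrt{NI(z;Z)})$. Using both signs gives
$$\Big|\mathbb E\sum_xv_x(\Theta_x-\mathbb E\Theta_x)\Big|\lesssim\eta\delta N.$$

Since $\Theta_x$ is subgaussian in $z_x$, we may replace it by its average over $z_x$, at total cost $O(\sqrt{N\mathcal I})$. That average is a Lipschitz function of $b_x$. It vanishes at 1 and equals $C'(t)\asymp1$ at 0. So it is within $O(\sigma(t))$ of $C'(t)\mathbf1_{x\notin P}$ in mean square. Cauchy–Schwarz now gives
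$$\Big|\mathbb E\sum_xv_x\big(\mathbf1_{x\in S}-\Pr(x\in S)\big)\Big|\lesssim\eta\delta N.$$
We have $\delta\lesssim\Pr(x\in S)\le1/2+o(1)$. For small $\eta$, it follows that $\mathbb E|v-\bar f|^2\gtrsim\delta N$.

**Step 2: $M$ has many moderate singular values.** Apply the I-MMSE relation to the signal $\bar f+\varepsilon M\xi'$. Its mutual information with $Z$ is at most $I(z;Z)+\frac12\kappa\varepsilon^2\mathbb E\|M\|^2$. By (12),
$$\mathbb E|v-\bar f|^2\lesssim\mathbb E\Psi(M)/\kappa+\eta\delta N.$$
Thus $\mathbb E\Psi(M)\gtrsim\kappa\delta N$.

Put $T=L^2/(\kappa\varepsilon^2)=e^{O(\log^3m)}$. Singular values with $s_i^2>T$ contribute $O(\kappa\delta N/L)$ to $\mathbb E\Psi(M)$. Let $M_1$ be obtained from $M$ by deleting them. Then $\mathbb E\|M_1\|^2\gtrsim\delta N$.

Choose an independent uniform flat $F$ of codimension $j=\lceil\log^4m\rceil$, and keep only the rows of $M_1$ in $F$. Two distinct points both lie in $F$ with probability at most $4^{-j}$. So the off-diagonal part of the Gram matrix of these rows has expected squared norm
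$$\lesssim4^{-j}TL\delta N=o(\delta|F|).$$
Its diagonal entries are at most $1/\varepsilon$. Hence its eigenvalues above $2/\varepsilon$ have expected sum $o(\delta|F|)$. Delete the corresponding singular values too. The resulting matrix $M_2$ satisfies
$$M_2M_2^T\preceq(2/\varepsilon)\,\mathrm{Id},\qquad\mathbb E\langle M_2,M_F\rangle=\mathbb E\|M_2\|^2\gtrsim\delta|F|,$$
where $M_F$ consists of the rows of $M$ in $F$.

**Step 3: contradiction with Proposition 2.** Write $z=\sqrt{1-\varepsilon}\,z'+\sqrt\varepsilon\,z''$, and evaluate $M_2$ at $z'$. Add conditionally independent Gaussian noise to $\sqrt{\varepsilon/2}\,M_2z''$ to obtain a vector $G$ that is standard Gaussian in $\mathbb R^F$ given $(z',F)$. Gaussian integration by parts gives $\mathbb E\langle G,f_F(z)\rangle\gtrsim\varepsilon\delta|F|$.

Replace $\chi(b(s))$ by $\mathbf1_{S(s)}$. The added noise contributes nothing, and the rest changes by $O(\sqrt{k\Delta}\,\delta|F|)$. Therefore
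$$\operatorname{avg}\mathbb E\langle G,\mathbf1_{S(s)\cap F}\rangle\gtrsim\varepsilon\delta|F|.\tag{13}$$
Clipping each $G_x$ to $[-\log^2m,\log^2m]$ does not affect this bound. Call the clipped vector $\tilde G$.

Take $D$ and $\gamma$ from Proposition 2; here $\gamma\lesssim\lambda\log^4m$. Given all the other variables, include each $x\in F$ in a set $U$ independently with probability $R_D-\gamma+c\,\tilde G_x/\log^2m$, for a small constant $c$. Given $F$ alone, the inclusions are independent with probability $R_D-\gamma$. For every set $S$,
$$|S\cap U|\le\operatorname{rk}_D(S\cap F)+\dim(D^\perp)_U.$$
By Fact 2 and Proposition 2, the left side of (13) is therefore at most $m^{-0.4}\delta|F|$. This is a contradiction. ∎

*Proof of Theorem 2.* Let $\mathcal W=\max_{|u|\le t_0}u^2\bar q(t^*+u)$, attained at $u$. We first show that
$$\mathcal W\lesssim\mathcal V\lesssim\mathcal W\log(1/\mathcal W)+N^{-3/2}.\tag{14}$$
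For the upper bound, integrate (2) inward from $t^*\pm t_0$, using (3) and Corollary 2 at the endpoints. For the lower bound, (2) shows that both $\mathbb E\alpha$ and $\mathbb E\beta$ are $\gtrsim N|u|\bar q(t^*+u)$ between $t^*+u/4$ and $t^*+u/2$.

Suppose $\mathcal V\ge1/N$ and $\mathcal V'\le K\mathcal V$, with $K\ge1$. Put $\delta=\bar q(t^*+u/2)$. By maximality, $\bar q\in[\delta/4,\delta]$ between $t^*+u/2$ and $t^*+u$. By (4) and (14), $\int\sigma\lesssim K\log(1/\mathcal W)u^2\delta$. Choose a center at random in the middle third of that range. Markov's inequality then gives, for any $\eta\in[m^{-5},1]$, an occupied $(\delta,k,\eta)$-calm interval with
$$\Delta\asymp\eta|u|,\qquad k\lesssim K\log(1/\mathcal W)/\eta.$$

Assume first that $\mathcal V(1/4)\ge e^{-3\log^3m}$. The mean value theorem for $\log\mathcal V$ gives $\theta\in[1/4,1/2]$ with $K\lesssim\log^3m$.

- If $|u|<m^{-300}$, take $\eta=m^{-5}$. This contradicts Corollary 1.
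- Otherwise, $\delta\ge e^{-\log^3m}$ by Corollary 2, and $|u|\lesssim\lambda\log^3m$ by Lemma 3. A small constant $\eta$ contradicts Proposition 3.

So $\mathcal V(1/4)<e^{-3\log^3m}$.

Now assume that $\mathcal V(1/8)>N^{-1+\nu}$. There is $\theta\in[1/8,1/4]$ with $K\lesssim m$. If $|u|\ge m^{-300}$, Corollary 2 gives $\mathcal W\gtrsim m^{-600}e^{-\log^3m}$, which contradicts (14) and the bound just proved. So $\sqrt{\mathcal W}\le|u|<m^{-300}$, and Corollary 1 is contradicted again. ∎

## 8. The normal approximation

**Proposition 4.** *On the Gaussian channel, if $|C-\rho|\le N^{-1/2+2\nu}$, then $\mathbb E\min(\alpha,\beta)\lesssim N^{1/2-\nu}$.*

*Proof.* By Theorem 2 and (4), there is $\theta\le N^{-\nu}$ with $\int\sigma\lesssim N^{-1+2\nu}$. We first work at this $\theta$. Put $t_\pm=t^*\pm N^{-1/2+3\nu}$. Since $\mathcal W\lesssim N^{-1+\nu}$, integrating (2) gives
$$\mathbb E\alpha(t_+)+\mathbb E\beta(t_-)\lesssim N^{1/2-2\nu},\qquad|C(t^*)-\rho|\lesssim N^{-1/2+\nu}.$$

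Take $\Delta=N^{-1/2-40\nu}$. By Markov's inequality, $[t-\Delta,t+\Delta]$ is $(1,N^{60\nu},N^{-20\nu})$-calm for all $t\in[t_-,t_+]$ outside a set of measure $O(N^{-1/2-18\nu})$. With $Q=|b|^2/N$, Proposition 1 gives
$$\int_{t_-}^{t_+}\mathbb E[Q(1-Q)]\,dt\lesssim N^{-1/2-16\nu}.$$

The process $1-|\mu|^2/N$ is a supermartingale. Also $\max_x|h_x|=O(\sqrt m)$ with probability $1-N^{-9}$. So (1) gives, for $s\le s'$,
$$\mathbb E[u^0(s)u^1(s')]\le N^{o(1)}\,\mathbb E[Q(s)(1-Q(s))]+O(N^{-9}).$$
The minimum of two nonnegative numbers is at most their geometric mean. Hence, for $t\in[t_-,t_+]$,
$$\mathbb E\min\Big(\int_{t_-}^tu^0,\int_t^{t_+}u^1\Big)\le N^{-1/2-6\nu}.$$

By (2), each of the variables
$$\alpha(t)-\alpha(t_+)-N\int_t^{t_+}u^1,\qquad\beta(t)-\beta(t_-)-N\int_{t_-}^tu^0$$
is the logarithm of an exponential martingale, so its positive part has mean at most 1. Also $\mathbb E\beta^+\le\mathbb E\beta+1$. Thus $\mathbb E\min(\alpha,\beta)\lesssim N^{1/2-2\nu}$.

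It remains to return to $\theta=0$ at the same capacity. We have
$$H(X|Y)=\mathbb E(\rho N-\iota)^++\mathbb E\min(\alpha,\beta).$$
The left side does not increase when $\theta$ decreases. The variable $\iota$ is a sum of i.i.d. terms with unchanged mean, whose variance changes by $O(\theta)$. By the Berry–Esseen theorem in Wasserstein distance, $\mathbb E(\rho N-\iota)^+$ changes by $O(\theta\sqrt N+1)$. ∎

*Proof of Theorem 1.* Every code satisfies $P_e\ge\Pr(\iota\le\rho N-\log N)-1/N$; see [4]. With the central limit theorem, this gives the lower bound. For the upper bound, monotonicity in $s$ lets us assume $|C-\rho|\le N^{-1/2+\nu}$.

Split the output into two conditionally independent Gaussian observations, with SNRs $s-\gamma$ and $\gamma=N^{-1/2-\nu/4}$. Apply Proposition 4 to the first. Since $\alpha\le\beta$ when $\iota\ge\rho N$, and $\mathbb Ee^{-\beta}\le1$,
$$\Pr(\alpha>N^{1/2-\nu/2})\le\Pr(\iota<\rho N)+o(1)=\bar\Phi\Big((C-\rho)\sqrt{N/V}\Big)+o(1).$$
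The last equality uses $\gamma\sqrt N\to0$. Outside this event, $X$ belongs to the list of the $\exp(N^{1/2-\nu/2})$ most likely codewords.

Let $\hat X$ be the member of the list that is most likely according to the second observation. A fixed word at distance at least $N^{1-\nu/8}$ from $X$ beats $X$ with probability at most $\exp(-\frac12N^{1/2-3\nu/8})$. A union bound over the list shows that $\hat X$ is within distance $N^{1-\nu/8}$ of $X$, apart from a further probability $o(1)$.

Finally, use the whole output to choose the most likely codeword within that distance of $\hat X$. An error requires a codeword within distance $2N^{1-\nu/8}$ of $X$ to beat $X$. By the Bhattacharyya bound and Fact 3, this has probability $o(1)$. Maximum likelihood decoding is at least as good as this procedure. ∎

## 9. Conclusion

Reed–Muller codes of constant rate are second-order optimal on the binary-input Gaussian channel. The proof needs smooth noise, and it needs a less capable channel of the same capacity. The BSC has neither, and our argument does not cover it. Whether Theorem 1 holds for the BSC, and whether an efficient decoder can approach this performance, are left open here.
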